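# The exact range of the global $p$-adic monodromy theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berger proved that de Rham representations are potentially semistable. Liu and Zhu conjectured that a de Rham local system on a rigid variety likewise becomes semistable on a finite étale cover. We determine the Hodge–Tate types for which this holds on all smooth varieties: they are those in which no two weights are consecutive.

For these types it is enough to trivialize the local system modulo $p$ (modulo $4$ if $p=2$) and to extend the base field. For every other type the conjecture fails on a quasi-compact separated variety, even if one allows alterations, or projective covers of any relative dimension. The basic counterexample has rank two over $\mathbf Z_{p^2}$, and its fibres are quadratic twists of crystalline representations.

**Contents**

- Introduction
- 1\. Recollections and notation
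- 2\. Horizontal Hodge filtrations
- 3\. A loop of $p$-power order
- 4\. A local system of rank two
- 5\. Projective covers and alterations
- Bibliography

## Introduction

### 0.1. Generalities and notation

Let $K$ be a complete discretely valued extension of $\mathbf Q_p$ with perfect residue field $k$. Write $C$ for the completion of $\overline K$, and $I_K\subset G_K$ for the inertia group. Put $\mathbf p=p$ if $p$ is odd and $\mathbf p=4$ if $p=2$.

A *variety* is a rigid analytic variety. A *local system* is an étale local system of finite free $\mathcal O_E$-modules, for some finite extension $E$ of $\mathbf Q_p$. A de Rham local system $\mathbf L$ on a smooth variety $X$ has an associated filtered bundle with connection $\mathbf D_{\rm dR}(\mathbf L)$ [Sc1, LZ]. If $\mu$ is a multiset of integers, $\mathbf L$ has *type* $\mu$ when its Hodge–Tate weights are $\mu$ at every embedding of $E$. We call $\mathbf L$ *semistable* if its fibre at every classical point is semistable.

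When $X$ is a point, $\mathbf L$ becomes semistable over a finite extension of $K$. This is Berger's theorem [Be], which rests on the theorem of André, Kedlaya and Mebkhout on $p$-adic differential equations. Morita [Mo] and Ohkubo [Oh] extended it to imperfect residue fields.

Liu and Zhu [LZ, Remark 1.4] conjectured that in general $\mathbf L$ becomes semistable on a finite étale cover of $X$. An extension of $K$ is not enough [LL]. Shimizu treated local systems with a single weight [Sh1], and neighbourhoods of classical points [Sh2]. Diao, Moon and Yao [DMY] treated projective curves, allowing ramified covers. Du [Du] proved the statement locally around every adic point of a smooth variety. We study when this local theorem has a global form.

### 0.2. The global monodromy theorem

The Hodge filtration is *horizontal* if it is stable under the connection. By Griffiths transversality, this holds whenever no two weights are consecutive.

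**Theorem 0.1.** *Let $X$ be smooth and geometrically connected over $K$, and let $\mathbf L$ be a de Rham local system with horizontal Hodge filtration.*

1. *For $x,y\in X(\overline K)$, the fibres $\mathbf L_x$ and $\mathbf L_y$ are isomorphic as representations of some open subgroup of $I_K$.*
2. *If $\mathbf L/\mathbf p$ is trivial and $\mathbf L_x$ is semistable for one $x\in X(K)$, then $\mathbf L$ is semistable.*

No quasi-compactness is assumed. Combined with Berger's theorem at one point, this proves the Liu–Zhu conjecture for such $\mathbf L$, with an explicit cover.

### 0.3. Consecutive weights

As soon as two weights are consecutive, the conjecture fails.

**Theorem 0.2.** *There exist a smooth, separated, quasi-compact, geometrically connected variety $X$ over $\mathbf Q_{p^2}$, and a de Rham $\mathbf Z_{p^2}$-local system $\mathbf L$ of type $\{0,1\}$ on $X$, with the following properties.*

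1. *Every classical fibre of $\mathbf L$ is the twist of a crystalline representation by a character of order at most $2$.*
2. *Let $K\supset\mathbf Q_{p^2}$, and let $X'\to X_K$ be surjective and either projective, or proper and generically finite. Then $\mathbf L$ is not semistable on $X'$.*

Finite étale covers are a special case of (2). The rank is minimal, since the Hodge filtration is always horizontal in rank one. Together the two theorems give the following classification.

**Theorem 0.3.** *For a finite multiset of integers $\mu$, the following are equivalent.*

1. *No two elements of $\mu$ differ by $1$.*
2. *On a smooth geometrically connected variety over a finite extension of $K$, a de Rham local system of type $\mu$ is semistable as soon as it is trivial modulo $\mathbf p$ and semistable at one rational point.*
3. *Every de Rham local system of type $\mu$ on a smooth connected variety over $K$ becomes semistable on a finite étale cover.*
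4. *Every de Rham local system of type $\mu$ on a smooth, separated, quasi-compact variety over $K$ becomes semistable after some surjective base change that is projective, or proper and generically finite.*

Forgetting the coefficients in Theorem 0.2 gives a $\mathbf Z_p$-local system with weights $0,0,1,1$. The same equivalence therefore holds for $\mathbf Z_p$-local systems with weights in a prescribed *set*.

Our $X$ is not proper and has large dimension. We do not decide the conjecture for proper varieties when two weights are consecutive, nor for $\mathbf Z_p$-local systems of rank two.

### 0.4. Plan of the article

Chapter 1 states the results that we quote. Chapter 2 proves Theorem 0.1, by showing that the Sen operator is a constant matrix. It is independent of the later chapters.

The counterexample imitates the quotient of Drinfeld's half-plane by $\mathrm{SL}_2(\mathbf Q_p)$, which has very few finite covers. Replacing this group by a dense arithmetic subgroup leads to a variety, but creates congruence covers. Chapter 3 provides a device that removes them. Chapter 4 builds a counterexample for finite étale covers, and Chapter 5 deduces Theorems 0.2 and 0.3.

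## 1. Recollections and notation

The material in this chapter is known. From now on, a *cover* is a finite étale surjection.

### 1.1. Covers and tubes

We use two standard facts.

**(C1)** Covers of a projective space bundle over $S$ are equivalent to covers of $S$. If $Y$ is geometrically connected, pullback of covers along $S\times Y\to S$ is fully faithful.

**(C2)** Let $Y$ be a closed subvariety of a quasi-compact separated variety. Covers of $Y$, and morphisms between them, extend to an open neighbourhood of $Y$, and the germ of the extension is unique.

Let $\mathbf U_r$ be the additive group $\{|z|\le|p|^r\}$. Let $\mathbf G_r$ be the affinoid subgroup of $\mathrm{SL}_2$ of matrices congruent to $1$ modulo $p^r$. The next lemma is a form of Berkovich's continuity principle [Bk].

**Lemma 1.1.** *Suppose that $\mathbf H_r=\mathbf U_r$ or $\mathbf G_r$ acts on a quasi-compact separated variety $S$, and let $T\to S$ be a cover. After increasing $r$, the action lifts uniquely to $T$.*

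*Proof.* The two pullbacks of $T$ to $\mathbf H_r\times S$ agree on $\{1\}\times S$. By (C2) they agree everywhere once $r$ is increased. Uniqueness and associativity follow because $\mathbf H_r$ is geometrically connected. ∎

By uniqueness, this *canonical lift* commutes with $\mathrm{Aut}(T/S)$. It is also compatible with restriction and with automorphisms that normalize the action.

Let $\overline Y\subset\mathbf P^N_{\mathbf F_p}$ be locally closed. Its *tube* is the generic fibre of the formal dilatation along $\overline Y$. This is the quasi-compact open subset of $\mathbf P^N$ locally defined by $|f_i|\le|p|$, where the $f_i$ lift equations of $\overline Y$. The special fibre of the dilatation maps to $\overline Y$, so étale torsors on $\overline Y$ give torsors on the dilatation and on the tube.

### 1.2. Galois representations

Let $H$ be a complete discretely valued extension of $\mathbf Q_p$ whose residue field has a finite $p$-basis. Let $H_0\subset H$ be the fraction field of a Cohen ring, equipped with a Frobenius lift.

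**Theorem 1.2** ([Br, Mo, Oh]). *Every de Rham representation of $G_H$ is potentially semistable. If $V$ is semistable, $D=\mathbf D_{\rm st}(V)$ is an $H_0$-vector space with an integrable connection and horizontal operators $\varphi$ and $N$, and $H\otimes D=\mathbf D_{\rm dR}(V)$. The tensor functor $V\mapsto(D,\mathrm{Fil})$ is fully faithful. Every subspace stable under $\nabla,\varphi,N$ satisfies $t_H\le t_N$, with equality for $D$.*

Here $t_H$ and $t_N$ are the Hodge and Newton numbers.

**Theorem 1.3** ([Sen]). *Let $V$ be a Hodge–Tate representation of $G_K$. Let $\Theta\in\mathrm{End}(V)\otimes C$ be its Sen operator, which acts by $i$ on the summand of weight $i$. The Lie algebra of the image of $I_K$ is the smallest $\mathbf Q_p$-subspace of $\mathrm{End}(V)$ whose $C$-span contains $\Theta$.*

### 1.3. The two towers

Put $G=\mathrm{SL}_2(\mathbf Q_p)$ and $\Omega=\mathbf P^1\setminus\mathbf P^1(\mathbf Q_p)$. Let $Q^1$ be the group of elements of norm $1$ in the quaternion division algebra over $\mathbf Q_p$.

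**Theorem 1.4.**

1. ([Dr, RZ]) *Over $\mathbf Q_{p^2}$, the Tate module of the universal special formal module gives a $\mathbf Z_{p^2}$-local system $\mathbf L_\Omega$ on $\Omega$, of type $\{0,1\}$, with crystalline fibres. It carries a continuous action of $G$, in which $-1$ acts by $-1$.*
2. ([Fa, GH, SW1]) *Let $\mathcal M$ be the $\mathrm{SL}_2(\mathbf Z_p)$-torsor over the height two Lubin–Tate disc over $C$ that classifies bases of the Tate module with a fixed determinant. It has commuting actions of $G$ and $Q^1$, and their two elements $-1$ act identically. There is a $G$-equivariant map $\mathcal M\to\Omega_C$, and $\mathcal M$ is a pro-étale $G$-torsor over $\mathbf P^1_C$.*

### 1.4. Fundamental groups and congruence subgroups

**Theorem 1.5** (Drinfeld's lemma, [SW2, Lecture 16]). *Let $X_1,\dots,X_n$ be connected quasi-compact separated $\mathbf F_p$-schemes. Finite étale schemes over $\prod X_i$, equipped with commuting partial Frobenii whose product is the absolute Frobenius, are equivalent to finite $\prod\pi_1(X_i)$-sets.*

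**Theorem 1.6** ([Me, Se1]). *For a prime $\ell$, every subgroup of finite index in $\mathrm{SL}_2(\mathbf Z[1/\ell])$ contains a principal congruence subgroup.*

## 2. Horizontal Hodge filtrations

This chapter proves Theorem 0.1. Both assertions concern only inertia groups, so we assume that $k$ is algebraically closed. Put $F=W(k)[1/p]$.

### 2.1. Shilov points

Let $H$ be the completed residue field at a Shilov point of a smooth $K$-affinoid. It is discretely valued, and its residue field is finitely generated over $k$.

**Proposition 2.1.** *Let $V$ be a de Rham representation of $G_H$ with horizontal Hodge filtration. On an open subgroup of the inertia group of $H$, it is isomorphic to the pullback of a semistable representation of $G_{K'}$, for some finite $K'/K$.*

*Proof.* Replace $H$ by its completed maximal unramified extension. By Theorem 1.2 and Epp's theorem [Ep], after finite extensions of $H$ and $K$ we may assume that $V$ is semistable and that $H=K\otimes_FH_0$. The residue field of $H$ is separably closed, and its largest perfect subfield is $k$. The fields of constants of $H_0$ and $H$ are therefore $F$ and $K$.

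Let $D=\mathbf D_{\rm st}(V)$. Its slope filtration $D_{\le\lambda}$ is horizontal. The graded pieces are isoclinic, so they have trivial connection, because the residue field is separably closed [Ka]. Thus the connection on $D$ is unipotent. We show that it is trivial.

Let $\mathfrak z$ be the $F$-vector space of horizontal endomorphisms $z$ of $D$ such that:

- (a) $z(D_{\le\lambda})\subset D_{<\lambda}$ for all $\lambda$;
- (b) for every $m$, the diagonal action of $z$ preserves every horizontal subspace of $D^m$.

Suppose that the connection is nontrivial. Its differential Galois group is then unipotent and nontrivial. The Lie algebra of this group is a nonzero horizontal subspace of $\mathrm{End}(D)$. It preserves all subobjects of the $D^m$ and acts by zero on trivial subquotients. Being a unipotent connection, it contains a nonzero horizontal vector. Hence $\mathfrak z\ne0$.

Frobenius is bijective on the finite-dimensional space $\mathrm{End}(D)^{\nabla=0}$. Suppose that $\varphi(z)\in\mathfrak z$. For every horizontal $W\subset D^m$, the endomorphism $\varphi(z)$ preserves $\varphi^*W\subset D^m$, so $z$ preserves $W$ by faithful flatness. Condition (a) descends in the same way. Thus $\varphi^{-1}\mathfrak z\subset\mathfrak z$, and equality follows by counting dimensions.

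Applying (b) to the graph of $N$ shows that $\mathfrak z$ commutes with $N$. Applying it to
$$\mathrm{Fil}^i\subset K\otimes_FD\simeq D^{[K:F]}$$
shows that $\mathfrak z\subset\mathrm{Fil}^0$. So $H_0\otimes\mathfrak z$ is a subobject of $\mathbf D_{\rm st}(\mathrm{End}\,V)$ with $t_H\ge0$. By (a) all its slopes are negative. This contradicts $t_H\le t_N$.

Consequently $D=H_0\otimes_FD_0$, where $D_0=D^{\nabla=0}$. The filtration is horizontal, so it comes from $K\otimes_FD_0$, and $D_0$ is weakly admissible. By [CF], $D_0=\mathbf D_{\rm st}(V_0)$ for a semistable representation $V_0$ of $G_K$. Full faithfulness identifies $V$ with the pullback of $V_0$. ∎

### 2.2. Constancy of the Sen operator

Let $U\subset X$ be an affinoid with a toric chart. Enlarging $K$, we may assume that it is geometrically connected. Let $\widetilde U=\varprojlim U_i$ be the limit of the pointed connected covers of $U_{\overline K}$. It is affinoid perfectoid, and $\widehat{\mathcal O}(\widetilde U)$ is the completion of $\varinjlim\mathcal O(U_i)$ for the spectral norm.

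**Lemma 2.2.** *If $f\in\widehat{\mathcal O}(\widetilde U)$ takes a value in $C$ at every point above the Shilov boundary of $U$, then $f\in C$.*

*Proof.* Given $\varepsilon>0$, choose $g\in\mathcal O(U_i)$ with $\|f-g\|\le\varepsilon$. Let $c$ be the value of $g$ at some classical point. Write $\|g-c\|=|a|$ with $a\in\overline K$, and suppose that $|a|>\varepsilon$.

The reduction of $(g-c)/a$ is nonzero and vanishes somewhere. The reduction of $U_i$ is connected, so this function is nonconstant on some irreducible component. At the corresponding Shilov point, $|g-c'|\ge|a|$ for every $c'\in C$. This contradicts the hypothesis on $f$. Hence $\|f-c\|\le\varepsilon$, and $\varepsilon$ was arbitrary. ∎

*Proof of Theorem 0.1.* We regard $\mathbf L$ as a $\mathbf Z_p$-local system. Take $\mathrm{gr}^0$ of the de Rham comparison isomorphism, and then the kernel of the Higgs field on both sides. The Higgs field on $\mathrm{gr}\,\mathbf D_{\rm dR}(\mathbf L)$ is zero, and its kernel on $\mathrm{gr}^0\mathcal O\mathbb B_{\rm dR}$ is $\widehat{\mathcal O}$ [Sc1, §6]. We obtain a decomposition on the pro-étale site:
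$$\mathbf L\otimes\widehat{\mathcal O}\simeq\bigoplus_i\mathrm{gr}^{-i}\mathbf D_{\rm dR}(\mathbf L)\otimes\widehat{\mathcal O}(i).$$
Let $\Theta$ act by $i$ on the $i$-th summand. After trivializing $\mathbf L$ on $\widetilde U$, it is a matrix with entries in $\widehat{\mathcal O}(\widetilde U)$. Its value at a classical point is the Sen operator of the fibre.

At a Shilov point the Hodge–Tate decomposition is also unique [Hy]. Proposition 2.1 therefore shows that the value of $\Theta$ there has entries in $C$. By Lemma 2.2, $\Theta$ is a constant matrix.

Let $x,y\in U(\overline K)$, and identify $\mathbf L_x$ with $\mathbf L_y$ by lifting both points to $\widetilde U$. The Sen operator of $\mathbf L_x\oplus\mathbf L_y$ is $(\Theta,\Theta)$. By Theorem 1.3, the Lie algebra of the image of inertia lies in the diagonal. So the two actions $\rho_x,\rho_y$ agree on an open subgroup. Any two points of $X(\overline K)$ are joined by a finite chain of such affinoids, which proves (1).

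For (2), let $y$ be defined over $K'$ and let $g\in I_{K'}$. By (1), $\rho_x(g)^m=\rho_y(g)^m$ for some $m\ge1$. Both matrices are congruent to $1$ modulo $\mathbf p$, and the logarithm is injective on such matrices. Hence $\rho_x(g)=\rho_y(g)$. So $\mathbf L_y$ and $\mathbf L_x$ agree on all of $I_{K'}$, and $\mathbf L_y$ is semistable. ∎

## 3. A loop of $p$-power order

A cover of a cycle of projective lines is geometrically trivial on each line, so it has a monodromy permutation around the cycle. We construct a space containing a cycle around which a $\mathbf Z_p$-torsor has infinite monodromy, while every cover has monodromy of $p$-power order.

### 3.1. The construction

Give $\mathbf P^{14}_{\mathbf Z_p}$ five blocks of coordinates $(\lambda_i,x_i,y_i)$, for $0\le i\le4$. If $z=(x,y)$, let $[z]_i$ be the vector with $(1,x,y)$ in block $i$ and zeros elsewhere. Put
$$\phi(x,y)=(x^p,y),\qquad\sigma(x,y)=(y,x).$$
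For each of the six triples
$$(i,j,f)=(0,1,\mathrm{id}),\ (1,2,\mathrm{id}),\ (2,0,\phi),\ (0,3,\mathrm{id}),\ (3,4,\mathrm{id}),\ (4,0,\sigma),$$
consider the *cylinder*
$$\mathbf A^2\times\mathbf P^1\to\mathbf P^{14},\qquad(z,[s:t])\mapsto s[z]_i+t[f(z)]_j .$$
Consider also the subspace $\mathbf P^4$ on which all $x_i,y_i$ vanish. These seven maps are finite over the open set where some $\lambda_i$ is nonzero.

Let $\overline Y$ be the union of their images over $\mathbf F_p$. Let $Y$ be the union of their rigid analytic images, with $z$ restricted to the closed unit bidisc. Then $Y$ lies in the tube of $\overline Y$. Setting $z=(1,0)$ in the first three cylinders gives a triangle of lines $\Delta\subset Y$.

**Lemma 3.1.** *There is a $\mathbf Z_p$-torsor $\chi$ on $\overline Y$ whose restriction to $\Delta_{\mathbf F_p}$ is induced from the $\mathbf Z$-torsor that unwinds the triangle.*

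*Proof.* On $\mathbf A^2_{\mathbf F_p}$ take the Artin–Schreier–Witt torsor
$$\mathrm F w-w=[x]+[y]-1.$$
Lift $\phi$ to it by $w\mapsto w+[x]$, and lift $\sigma$ by $w\mapsto w$. Both lifts are the identity above the origin.

Pull this torsor back to each cylinder, and put its fibre at the origin on $\mathbf P^4$. The cylinders meet one another only at their ends, and meet $\mathbf P^4$ only along $z=0$. Since $\phi$ and $\sigma$ are universal homeomorphisms, the two lifts give a descent datum along the finite surjection onto $\overline Y$. Such data are effective for finite étale schemes.

Above $(1,0)$ the torsor is $W(\mathbf F_p)=\mathbf Z_p$, and the lift of $\phi$ is $w\mapsto w+1$. ∎

### 3.2. Application of Drinfeld's lemma

**Proposition 3.2.** *Let $B$ be an open neighbourhood of $Y$, in $\mathbf P^{14}$ or in a variety containing it. The monodromy around $\Delta$ of any cover of $B_K$ has $p$-power order.*

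*Proof.* Let $T$ be the restriction of the cover to the bidisc $\{[z]_0\}$. By (C1), the two chains of cylinders give isomorphisms
$$\alpha:T\simeq\phi^*T,\qquad\beta:T\simeq\sigma^*T.$$
Both are the identity above the origin, since the corresponding triangles lie in $\mathbf P^4$. The monodromy in question is $\alpha$ above $(1,0)$.

Conjugating $\alpha$ by $\beta$ gives an isomorphism $\alpha'$ for the map $(x,y)\mapsto(x,y^p)$. It commutes with $\alpha$, as can be checked above the origin. In particular $T\simeq\Phi^*T$, where $\Phi(x,y)=(x^p,y^p)$.

We first show that $T$ has good reduction. By the reduced fibre theorem, we may enlarge $K$ so that $\mathcal O(T)^\circ/\pi$ is reduced, where $\pi$ is a uniformizer. Let $R$ be the localization of $\mathcal O_K\langle x,y\rangle$ at $(\pi)$, and let $R'$ be its normalization in $T$.

Through $T\simeq\Phi^*T$, the ring $\Phi^*R'$ is an order in $R'$. Their discriminants have the same valuation, so they are equal. Thus $R'/\pi$ stays reduced after Frobenius base change, and is therefore separable over $k(x,y)$. By purity of the branch locus, $\mathcal O(T)^\circ$ is étale over $\mathcal O_K\langle x,y\rangle$.

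Apply Theorem 1.5 to $\mathbf A^1\times\mathbf A^1\times\mathrm{Spec}\,\overline k$ and to the reduction of $(T,\alpha,\alpha')$. We get two commuting actions $\rho_1,\rho_2$ of $\Pi=\pi_1(\mathbf A^1_{\mathbf F_p},0)$ on the fibre at the origin. For $a\in\mathbf F_p$, the map $\alpha$ above $(a,0)$ is conjugate to $\rho_1(\mathrm{Frob}_a)^{\pm1}$.

The isomorphism $\beta$ shows that $\rho_1=\rho_2$ on the geometric subgroup $\Pi^{\rm geo}$. Hence $\rho_1(\Pi^{\rm geo})$ is abelian. It is a $p$-group, because the affine line has no nontrivial cyclic covers of degree prime to $p$. Finally $\rho_1(\mathrm{Frob}_0)=1$, so this $p$-group is all of $\rho_1(\Pi)$. In particular it contains $\rho_1(\mathrm{Frob}_1)$. ∎

## 4. A local system of rank two

We construct a variety $Z$ over $\mathbf Q_{p^2}$, fibred in affinoid subsets of $\Omega$, and a local system that is semistable on no cover of $Z$.

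### 4.1. The base

Let $v_0,v_1$ be adjacent vertices of the tree of $G$, with stabilizers $G_0=\mathrm{SL}_2(\mathbf Z_p)$ and $G_1$. Put $G_{01}=G_0\cap G_1$. Let $\Omega_i\subset\Omega$ be the affinoid above the closed ball of radius $1/2$ around $v_i$. Put
$$\Omega_{01}=\Omega_0\cap\Omega_1,\qquad\Omega_2=\Omega_0,\qquad\Omega_3=\Omega_0\cup\Omega_1.$$
All of these are geometrically connected.

Fix a prime $\ell\ne p$. Let $\Gamma_0,\Gamma_1,\Gamma_{01}$ be the intersections of $G_0,G_1,G_{01}$ with $\mathrm{SL}_2(\mathbf Z[1/p\ell])$. They are finitely presented dense subgroups, and $\Gamma_0=\mathrm{SL}_2(\mathbf Z[1/\ell])$. Let $u\in\Gamma_0$ be the unipotent matrix acting by $z\mapsto z+1$.

The base is built from four pieces $Y_0,\dots,Y_3$.

*The pieces $Y_0,Y_1,Y_2$.* Choose a finite simplicial complex $\Sigma=\Sigma_0\cup\Sigma_1$ such that $\Sigma_0$, $\Sigma_1$ and $\Sigma_{01}=\Sigma_0\cap\Sigma_1$ are connected, with fundamental groups $\Gamma_0,\Gamma_1,\Gamma_{01}$, compatibly with the inclusions. By attaching cylinders, arrange that:

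- $\Sigma_0$ contains a cycle of three edges that represents $u$ and is disjoint from $\Sigma_1$;
- $\Sigma_{01}$ contains a cycle of three edges that represents $-1$.

Embed $\mathbf P^{14}$ linearly in a large $\mathbf P^n$. Send the vertices of the first cycle to the vertices of $\Delta$, and the other vertices of $\Sigma$ to new coordinate points. Replacing each simplex by the linear space spanned by its vertices turns $\Sigma_0,\Sigma_1$ into subschemes $Y_0,Y_1$. (For this way of realizing groups, compare [Si].) The second cycle becomes a triangle of lines $\Delta'$. Let $Y_2$ be the set $Y$ of Chapter 3. It meets $Y_0\cup Y_1$ exactly in $\Delta$.

*The piece $Y_3$.* Let $\widetilde\Delta'\subset\mathbf P^5$ be a hexagon of coordinate lines, with its antipodal involution. It is a double cover of $\Delta'$. Consider also the double cover of Tate curves
$$\widetilde A=\mathbf G_m/p^{\mathbf Z}\longrightarrow A=\mathbf G_m/p^{2\mathbf Z},\qquad s\mapsto s^2.$$
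Covers of this kind underlie the example of [LL].

Embed $\widetilde A$ equivariantly in a projective space, and let $J$ be the projective join of $\widetilde\Delta'$ and $\widetilde A$. The involution acts freely on $J$. Put $Y_3=J/\{\pm1\}$; it contains $\Delta'$ and $A$. The bundle $\mathcal O_J(1)$ descends to an ample bundle $\mathcal L$ on $Y_3$ that restricts to $\mathcal O_{\Delta'}(1)$.

For $m$ large, restrict the degree $m$ monomials on $\mathbf P^n$ to $\Delta'$ and extend them to sections of $\mathcal L^m$. Adjoin a basis of the sections vanishing on $\Delta'$. This embeds $Y_3$ in some $\mathbf P^N$, where it meets the Veronese image of $\mathbf P^n$ exactly in $\Delta'$. From now on all tubes are taken in $\mathbf P^N$.

*The neighbourhoods.* For $i=0,1$, let $B_i$ be the connected component containing $Y_i$ of the tube of $Y_{i,\mathbf F_p}$. For $i=2,3$, let $B_i$ be a small connected quasi-compact open neighbourhood of $Y_i$. These carry the following torsors.

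| Open set | Group | Origin of the torsor |
|---|---|---|
| $B_0$ | $\Gamma_0$ | the universal covering of $\Sigma_0$ |
| $B_1$ | $\Gamma_1$ | the universal covering of $\Sigma_1$ |
| $B_2$ | $u^{\mathbf Z_p}$ | $\chi$, from Lemma 3.1 |
| $B_3$ | $\{\pm1\}$ | $J\to Y_3$, extended by (C2) |

The induced $G$-torsors agree on $B_0\cap B_1$ and near $\Delta'$. They also agree near $\Delta$, for a suitable sign of $\chi$.

Each of $Y_2,Y_3$ is the intersection of its quasi-compact open neighbourhoods. By compactness of the constructible topology, we can shrink $B_2$ and $B_3$ so that their overlaps with the other $B_i$ lie in these neighbourhoods of $\Delta$ and $\Delta'$. We may also assume that $B_2$ meets only $B_0$.

### 4.2. The variety $Z$

Let $Z_i\to B_i$, with its local system, be the twist of $(\Omega_i,\mathbf L_\Omega)$ by the torsor on $B_i$.

For $i=2$ the group is profinite, and the twist is defined as follows. The group acts continuously on the affinoid $\Omega_0$ and on the covers that trivialize $\mathbf L_\Omega/p^j$. Twist their formal models by étale descent modulo each power of $p$, and pass to the limit. The resulting $Z_2$ is open in a $\mathbf G_a$-torsor over $B_2$, and $\mathbf U_1$ acts on it by translation.

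The $Z_i$ glue to a smooth, connected, quasi-compact variety $Z$ with a local system $\mathbf L$. The map $Z\to\bigcup B_i$ is separated, as one checks locally on the base, so $Z$ is separated. It has a $\mathbf Q_{p^2}$-point, so it is geometrically connected.

The fibres of $\mathbf L$ are crystalline, up to a quadratic twist over $B_3$. By [LZ], $\mathbf L$ is de Rham, and it has type $\{0,1\}$.

### 4.3. The covers of $Z$

In the rest of the article we freely replace $K$ by a finite extension.

**Proposition 4.1.** *Let $T$ be a cover of $Z_K$. There is a cover $T_\Omega$ of $\Omega_K$, with a continuous action of $G$, such that the restriction of $T$ to $A\times\Omega_3\subset Z_3$ is*
$$(\widetilde A\times T_\Omega|_{\Omega_3})/\{\pm1\}.$$

*Proof.* For $i=0,1$, restrict $T$ to the part of $Z_i$ above $Y_i$, and apply (C1) on each simplex. The universal covering of $\Sigma_i$ is simply connected, so we obtain a $\Gamma_i$-equivariant cover $T_i$ of $\Omega_i$. In the same way we obtain a $\Gamma_{01}$-equivariant isomorphism $T_0\simeq T_1$ over $\Omega_{01}$.

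Write $\rho$ for the action of $\Gamma_0$ on $T_0$, and $c$ for the canonical lift of $\mathbf G_r$. Since $c$ commutes with automorphisms of the cover, the formula
$$\delta(\gamma)=\rho(\gamma)c(\gamma)^{-1}$$
defines a homomorphism from $\Gamma_0\cap\mathbf G_r$ to the finite group $\mathrm{Aut}(T_0/\Omega_0)$. By Theorem 1.6, after increasing $r$ it factors through $\mathrm{SL}_2(\mathbf Z/M)$, with $M$ prime to $p\ell$.

We claim that $\delta(u^{p^r})$ has $p$-power order for large $r$. By Lemma 1.1, the action of $\mathbf U_r$ on $Z_2$ lifts to $T|_{Z_2}$, and over $\Delta$ this lift agrees with $c$. Let $B'\to B_2$ be the cover defined by $\chi$ modulo $p^r$, and choose $z_0\in\Omega_0(K)$.

Twisting the disc $z_0+\mathbf U_r$ gives a locally trivial $\mathbf U_r$-torsor over $B'$ that maps to $Z_2$. The pullback of $T$ to this torsor is equivariant, so it descends to a cover $T'$ of $B'$. The preimage of $\Delta$ in $B'$ is a cycle of $3p^r$ lines. By construction, the monodromy of $T'$ around it is $\delta(u^{p^r})^{\pm1}$, acting on the fibre at $z_0$. Proposition 3.2, applied to the composite cover $T'\to B_2$, proves the claim.

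The order of $\delta(u^{p^r})$ also divides $M$, so $\delta(u^{p^r})=1$. The image of $u^{p^r}$ normally generates $\mathrm{SL}_2(\mathbf Z/M)$. Hence $\delta=1$.

It follows that $\rho$ and $c$ combine into a continuous action of $G_0=\Gamma_0\cdot\mathbf G_r(\mathbf Q_p)$ on $T_0$. The analogue of $\delta$ for $T_1$ is also trivial near the identity, because this can be checked over $\Omega_{01}$. So $G_1$ acts continuously on $T_1$. By density, the gluing isomorphism is $G_{01}$-equivariant. The edge $v_0v_1$ is a fundamental domain for $G$, so the translates of $T_0$ and $T_1$ glue to a $G$-equivariant cover $T_\Omega$.

Finally, $J$ is the image of a $\mathbf P^1$-bundle over $\widetilde\Delta'\times\widetilde A$, with two sections mapping to $\widetilde\Delta'$ and to $\widetilde A$. By (C1), the two resulting pullbacks of $T$ to $\widetilde\Delta'\times\widetilde A\times\Omega_3$ are isomorphic, compatibly with the involution. The first is the pullback of $T_\Omega$, with the involution acting by $-1\in G$. Since $\widetilde\Delta'$ is geometrically connected, this isomorphism descends to $\widetilde A\times\Omega_3$. ∎

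### 4.4. Points that are not semistable

**Lemma 4.2.** *The element $-1\in G$ fixes a rank one point of $\mathcal M$ whose completed residue field has residue field $\overline k$.*

*Proof.* Choose the Lubin–Tate parameter $a$ so that $[p](X)\equiv aX^p$ modulo $(p,X^{p+1})$. Normalize $v(p)=1$. Let $x$ be the Gauss point with $v(a)=h$, where $h$ is irrational and $0<h<1/2$. Its residue field is $\overline k$, and its value group is $\mathbf Q+\mathbf Zh$. Choose $m\in\mathcal M$ above $x$, with stabilizer $I\subset\mathrm{SL}_2(\mathbf Z_p)$.

The Newton polygon of $[p]$ has vertices $(1,1)$, $(p,h)$ and $(p^2,0)$. So exactly $p^2-p$ points of order $p$ have valuation $h/(p^2-p)$. Above them lie $d_n=(p-1)p^{2n-1}$ points of order $p^n$. By successive Newton polygons, each of these has valuation $h/d_n$. They therefore form a single Galois orbit.

Thus $I$ is transitive on the corresponding subset $\mathcal V$ of the Tate module $\mathbf Z_p^2$.

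If $p$ is odd, the image of $I$ modulo $p$ has even order. So $I$ contains an element of order $2$, which must be $-1$.

If $p=2$, the group $Q^1$ contains quaternions $i,j$ with commutator $-1$. They fix $x$, because they act by automorphisms of the deformation ring. Choose $g_i,g_j\in\mathrm{SL}_2(\mathbf Z_2)$ such that $g_ii$ and $g_jj$ fix $m$. These matrices preserve $\mathcal V$, which is defined by valuations of torsion points.

After multiplying them by elements of $I$, we may assume that $g_i$ and $g_j$ fix the same vector of $\mathcal V$. They then commute. The commutator of $g_ii$ and $g_jj$ is $-1\in Q^1$. It fixes $m$, and it acts as $-1\in G$. ∎

**Proposition 4.3.** *Let $T$ be a cover of $Z_K$. After a finite extension of $K$, there is a point of $T(K)$ above $Z_3$ at which the quadratic character defined by the torsor on $B_3$ is ramified. The fibre of $\mathbf L$ at this point is not semistable.*

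*Proof.* The pullback of $T_\Omega$ to $\mathcal M$ is continuously $G$-equivariant. It therefore descends to a cover of $\mathbf P^1_C$ [Sc2], and this cover splits. So there is a $G$-equivariant map $\mathcal M\to T_{\Omega,C}$.

By Lemma 4.2, the involution $\iota=-1$ fixes a point $t$ of $T_{\Omega,C}$ with residue field $\overline k$. Translating by $G$, we may assume that $t$ lies above $\Omega_3$.

Enlarge $K$, and choose an $\iota$-equivariant semistable model of $T_\Omega|_{\Omega_3}$ on which $\iota$ does not exchange the two branches at any node. The point $t$ specializes to a closed point fixed by $\iota$. After a further extension, its residue class is an open disc $|z|<1$, or an open annulus $|b|<|z|<1$ whose two ends are preserved.

If $\iota$ fixes a classical point $t'$, enlarge $K$ so that $t'$ is rational, and let $d$ be a uniformizer of $K$.

Otherwise consider the invariant function $z\cdot\iota^*z$, which has degree $2$ on the residue class. Its fibre over a uniformizer $\pi$ consists of two points with $v(z)=v(\pi)/2$. They are exchanged by $\iota$, and they are conjugate over a ramified extension $K(\sqrt d)$. Let $t'$ be one of them.

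In both cases $(\sqrt d,t')$ defines a $K$-point of $(\widetilde A\times T_\Omega|_{\Omega_3})/\{\pm1\}$, and hence of $T$. The fibre of $\mathbf L$ there is $V\otimes\eta$, where $V$ is crystalline and $\eta$ is the character of $K(\sqrt d)$. If it were semistable, then so would be $\eta\subset V^\vee\otimes V\otimes\eta$. This is impossible, because $\eta$ is ramified and has finite order. ∎

## 5. Projective covers and alterations

We embed $Z$ in a variety with no hypersurfaces, that is, no nonempty closed analytic subsets of pure codimension one. On such a variety, projective morphisms are controlled by finite étale covers.

### 5.1. Removing the hypersurfaces

Let $\ell_1,\dots,\ell_4$ be distinct primes other than $p$. Let $S$ be the quotient of $\mathbf G_m^2$ by the lattice generated by $\gamma_1=(p\ell_1,\ell_2)$ and $\gamma_2=(\ell_3,p\ell_4)$. It is smooth and proper.

**Lemma 5.1.** *For every $K$, the torus $S_K$ has no hypersurface.*

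*Proof.* Line bundles on the analytic torus $\mathbf G_m^2$ are trivial [FP]. So a hypersurface is defined by a Laurent series $f$ with
$$f(\gamma_ix)=c_ix^{m_i}f(x),\qquad c_i\in K^\times,\ m_i\in\mathbf Z^2.$$
These relations force $\gamma_2^{m_1}=\gamma_1^{m_2}$. The four coordinates of the $\gamma_i$ are multiplicatively independent, so $m_1=m_2=0$. For the same reason $f$ is then a monomial, and has no zeros. ∎

Consequently, for smooth $U$, every hypersurface in $U\times S$ is pulled back from $U$.

**Proposition 5.2.** *There is a smooth, separated, quasi-compact, geometrically connected variety $X$ over $\mathbf Q_{p^2}$ such that no $X_K$ has a hypersurface. It contains $Z\times S\times P$ as an open subset, for a polydisc $P$. The local system $\mathbf L$ extends to $X$, and is locally a pullback from $Z$.*

*Proof.* Cover each $B_i$ by finitely many affinoids lying in standard charts of $\mathbf P^N$. For $i=0,1$, choose them so that the torsor is trivial. The part $U$ of $Z_i$ above such an affinoid has the following automorphisms, all of which preserve $\mathbf L$ up to isomorphism:

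- the element $u^p$, acting on the fibres;
- lifts of the translations by $p^r$ in each base coordinate, for $r$ large.

The lifts exist because small translations preserve the torsor. For $i=3$ this is Lemma 1.1. For $i=2$ it holds because they act trivially on the special fibre of a formal model.

No hypersurface of $U_K$ is invariant under all these automorphisms. Indeed $u^p$ has infinite orbits, so such a hypersurface would be a union of fibres. But an orbit of the translations is Zariski dense in a small polydisc of the base.

List all the resulting pairs (open set, automorphism) as $(U_e,g_e)$, and add the pair $(U_0,g_0)=(Z,\mathrm{id})$. Choose disjoint closed polydiscs $P_e\subset S$, and two disjoint closed polydiscs $P,P'\subset S$. Let $X$ be the union of the charts
$$Z\times S\times P,\qquad Z\times S\times P',\qquad U_e\times P_e\times S.$$
The last charts are glued to the first by inclusion, and to the second by $g_e\times\mathrm{id}\times\mathrm{id}$.

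Each overlap is a fibre product over the separated variety $Z\times S\times S$, so $X$ is separated. The pullbacks of $\mathbf L$ glue, since there are no triple overlaps.

Suppose that $X_K$ has a hypersurface. On the first two charts it is independent of the second coordinate. On the others it is independent of the third. Using $e=0$, we see that on the first two charts it is the preimage of one and the same subset $H\subset Z_K$. Using the other $e$, we see that $H\cap U_e$ is invariant under $g_e$. So $H$ is empty, and therefore so is the hypersurface, a contradiction. ∎

### 5.2. Reduction to finite étale covers

**Proposition 5.3.** *Let $X$ be as above, and let $X'\to X_K$ be projective and surjective. After a finite extension of $K$, there are a cover $T\to X_K$ and a dense Zariski open $X^\circ\subset X_K$ with the following property. If $K'/K$ is finite and $x\in X^\circ(K')$ lifts to $T(K')$, then $x$ lifts to $X'$ over a finite unramified extension of $K'$.*

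*Proof.* Write $X'\subset\mathbf P(\mathcal E)$, with $\mathcal E$ coherent of generic rank $n$. By GAGA, these data are algebraic over each affinoid of $X_K$.

On a dense Zariski open set, $\mathcal E$ is locally free and $X'$ is flat. There the frame bundle of $\mathcal E$ maps $\mathrm{GL}_n$-equivariantly to a Hilbert scheme of $\mathbf P^{n-1}$. Let $W$ be the Zariski closure of the image. It is geometrically irreducible.

An invariant rational function on $W$ gives a meromorphic function on $X_K$. Such a function is constant, since otherwise one of its level sets would be a hypersurface. By Rosenlicht's theorem, $W$ has a dense open orbit $\mathrm{GL}_n/H$. Let $X^\circ$ be the locus that maps to this orbit.

Enlarging $K$, choose an orbit $\mathrm{GL}_n/H'$ above it in the universal family. The projection factors as
$$\mathrm{GL}_n/H'\to\mathrm{GL}_n/H'H^\circ\to\mathrm{GL}_n/H,$$
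where $H^\circ$ is the identity component of $H$.

The second map is finite étale, and it defines a cover of $X^\circ$. Normalizing over each affinoid extends this cover to a finite map $T\to X_K$. By purity its branch locus is empty or a hypersurface, so $T$ is étale over $X_K$.

The fibres of the first map are homogeneous spaces under connected linear groups. They have points over the maximal unramified extension of $K'$, by the theorems of Lang, Steinberg and Springer [Se2, II.3.3 and III.2.4]. These points give the required lifts. ∎

### 5.3. Proofs of the main results

*Proof of Theorem 0.2.* Take $X$ and $\mathbf L$ from Proposition 5.2. Assertion (1) follows from §4.2.

Let $X'\to X_K$ be projective and surjective, and let $T$ be given by Proposition 5.3. Apply Proposition 4.3 to the restriction of $T$ to a slice $Z\times\{s\}\times\{s'\}$. We obtain a point of $T(K)$ where the quadratic character is ramified. This character is locally constant on $K$-points. So $\mathbf L$ fails to be semistable on a nonempty $p$-adically open subset of $T(K)$.

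Such a subset contains points above every dense Zariski open subset of $X^\circ$. The images of these points lift to $X'$ over unramified extensions, where the fibres of $\mathbf L$ are still not semistable.

If $X'\to X_K$ is proper and generically finite, apply this argument to the finite part of its Stein factorization. That part coincides with $X'$ above a dense Zariski open set. ∎

*Proof of Theorem 0.3.* Theorem 0.1 gives (1)$\Rightarrow$(2).

For (2)$\Rightarrow$(3), take a connected cover that trivializes $\mathbf L/\mathbf p$, and choose a classical point on it. By Berger's theorem, after a finite extension of $K$ this point is rational and its fibre is semistable. Apply (2) to the connected component containing it.

The implication (3)$\Rightarrow$(4) is immediate.

Finally, suppose that $\mu$ contains $a$ and $a+1$. Take the example of Theorem 0.2 over $K\mathbf Q_{p^2}$, and regard it as a variety over $K$. The local system
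$$\mathbf L(a)\oplus\bigoplus_{b\in\mu\setminus\{a,a+1\}}\mathbf Z_{p^2}(b)$$
has type $\mu$ and violates (4). ∎
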